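\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb A}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fn}{\mathfrak n}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\Fq}{\mathfrak q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ep}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Wave Front Sets of Global A-Packets: a Sharper Bound]
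{On Wave Front Sets of Global Arthur Packets of Classical Groups:
Central $L$-Values and a Sharper Upper Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jiang and Liu bounded the wave front set of a discrete automorphic representation of a classical group by the Barbasch--Vogan dual of its Arthur partition. For symplectic, metaplectic and orthogonal groups over any number field we prove a smaller bound, in which their inequalities are lowered one by one according to the vanishing of central values of quadratic twists. The new bound is attained under a non-vanishing condition for twists by $\GL_3$, which we verify in families of examples.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Waldspurger (\cite{W81}), the Fourier coefficients of a modular form of half-integral weight are governed by central values of quadratic twists of an $L$-function. On a general reductive group, Fourier coefficients are indexed by nilpotent orbits, and the first question is which of them vanish. For classical groups, Jiang and Liu (\cite{JL21}) gave an upper bound for the orbits that occur in the discrete spectrum. Their bound is read off from one unramified place. We show that central $L$-values impose a smaller bound.

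Let $k$ be a number field with ring of adeles $\BA$, and let $V$ be a non-degenerate symplectic or quadratic space over $k$. The group $G=G(V)$ is $\Sp(V)$, its metaplectic cover $\Mp(V)$, or $\SO(V)$, not necessarily quasi-split. Functions on $\Mp(V)$ are genuine. Put $\ep=0$ if the dual group of $G$ is orthogonal and $\ep=1$ if it is symplectic. An integer is called \emph{good} if it is even and $V$ is symplectic, or if it is odd and $V$ is quadratic. A partition $p=[p_1p_2\cdots]$ of $\dim V$ is of type $G$ if the parts that are not good have even multiplicity. We write $s_j(p)=p_1+\cdots+p_j$. For an automorphic representation $\pi$, let $\Fp(\pi)$ be the set of partitions attached to its non-zero generalized Whittaker--Fourier coefficients, and let $\Fp^m(\pi)$ be the set of maximal ones.

A discrete Arthur parameter for $G$ is a formal sum of distinct pairs
\[
\psi=(\tau_1,b_1)\boxplus\cdots\boxplus(\tau_r,b_r).
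\]
Here $\tau_i$ is a self-dual cuspidal representation of $\GL_{a_i}(\BA)$, of symplectic type exactly when $b_i\equiv\ep\pmod 2$. The degree $N=\sum a_ib_i$ is that of the standard representation of the dual group. If $\ep=0$, the determinant $\prod\omega_{\tau_i}^{b_i}$ is trivial for $\Sp(V)$ and is the discriminant character for $\SO(V)$. As in \cite{JL21}, we take the endoscopic classification as given, and we use the following part of it.

\begin{thm}[\cite{Ar13}, \cite{GI18}, \cite{CZ21}, \cite{Is23}]\label{arthur}
Every irreducible subrepresentation of the discrete spectrum of $G$ has, at almost all places, the Satake parameters of a unique discrete Arthur parameter.
\end{thm}

Let $\Pi_\psi(G)$ be the set of those with parameter $\psi$. For $j\ge1$ put
\[
\phi_j=\boxplus_{b_i=j}\tau_i,\qquad c_j=\sum_{b_i\ge j}a_i,\qquad C_j=c_1+\cdots+c_j .
\]
Thus $[c_1c_2\cdots]$ is the transpose of $p(\psi)=[b_1^{a_1}\cdots b_r^{a_r}]$. Let $\eta(\psi)$ be the largest partition $p$ of type $G$ such that
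\begin{equation}\label{JL}
s_j(p)\le C_j+\ep\qquad\text{for all }j.
\end{equation}
For the linear groups this is the Barbasch--Vogan dual of $p(\psi)$, by \cite[Lemma 3.3]{Ac03}.

\begin{conj}[Conjecture 4.2, \cite{J14}]\label{conj}
Let $G$ be a quasi-split classical group.
\begin{enumerate}
\item If $\pi\in\Pi_\psi(G)$ and $p\in\Fp(\pi)$, then $p\le\eta(\psi)$.
\item There is $\pi\in\Pi_\psi(G)$ with $\eta(\psi)\in\Fp(\pi)$.
\end{enumerate}
\end{conj}

Part (1) is the main theorem of \cite{JL21}. Its local analogue has since been proved for real groups in \cite{AIMV26}, and for split classical $p$-adic groups with $p$ large, under a further condition, in \cite{AC26}. These results give the same bound $\eta(\psi)$. Part (2) was proved for generic parameters in \cite{JL16a} and for some residual families in \cite{JL16b}.

Throughout, a central value is called non-zero if the partial $L$-function outside $S$ is non-zero at $\half$ for all large finite sets $S$ of places. For twists by characters, and for tempered representations, this is the same as non-vanishing of the complete $L$-value.

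\begin{defn}
A level $j\ge1$ is \emph{critical} if $j\equiv\ep\pmod2$ and $c_j$ is good. A critical level is \emph{obstructed} if $L(\half,\phi_j\otimes\chi)=0$ for every character $\chi$ of $k^\times\backslash\BA^\times$ with $\chi^2=1$. The partition $\eta^\flat(\psi)$ is obtained from $\eta(\psi)$ by moving $\min(2,\half\deg\phi_j)$ boxes from row $j$ to row $j+1$ at every obstructed level $j$.
\end{defn}

\begin{thm}[Main Theorem]\label{main}
For every $\psi$, every $\pi\in\Pi_\psi(G)$ and every $p\in\Fp(\pi)$,
\[
p\le\eta^\flat(\psi).
\]
\end{thm}

The inequalities are treated separately. Any orbit with $s_j(p)=s_j(\eta(\psi))$ at one critical level $j$ produces a non-vanishing quadratic twist of $\phi_j$, however small its other partial sums are. The second result goes in the opposite direction.

\begin{thm}\label{sharp}
Suppose that for each obstructed level $j$ there is a self-dual cuspidal representation $\sigma$ of $\GL_3(\BA)$ such that $L(\half,\phi_j\times\sigma)\ne0$ and $(\sigma,j+1)$ is not a summand of $\psi$. Then $\Fp^m(\pi)=\{\eta^\flat(\psi)\}$ for some $\pi\in\Pi_\psi(G)$. In the orthogonal case $G$ may have to be replaced by a pure inner form.
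\end{thm}

The hypothesis is empty when no level is obstructed. So the two theorems give a criterion for Part (2) of Conjecture \ref{conj}.

\begin{cor}
Let $G$ be $\Sp(V)$ or $\Mp(V)$. Some $\pi\in\Pi_\psi(G)$ has $\eta(\psi)\in\Fp(\pi)$ if and only if no level is obstructed.
\end{cor}

In Section 8 we show that the hypothesis of Theorem \ref{sharp} can be met over $\BQ$ for every partition $p(\psi)$ and every prescribed set of obstructed levels with $\deg\phi_j\ge4$. Hence $\eta^\flat(\psi)$ is the best bound in terms of these data. For example, there is a parameter $(1,1)\boxplus(\phi,2)\boxplus(\phi,4)$ for $\Sp_{24}$ with $\eta(\psi)=[8^24^2]$, whose packet has the largest partition $[8\,6^22^2]$. In particular neither $[6^4]$ nor $[8^21^8]$ occurs in it. When an obstructed level admits no $\sigma$, we prove the bound but do not determine the wave front set. Unitary groups are not considered.

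The proofs combine residues of Eisenstein series with the descent method of Ginzburg, Rallis and Soudry (\cite{GRS11}) and its twisted form (\cite{JZ20}). The use of residues to pass from periods to central values is due to Ginzburg, Jiang and Rallis (\cite{GJR04}). Replacing $(\tau,b)$ by $(\tau,b+2)$ through a residue, and the role of central values in this operation, come from M\oe glin (\cite{M08}, \cite{M11}). We prove directly the cases that we need, without local Arthur packets. For descents along one row, the parameters and $L$-values that we find are those suggested by \cite{GGP20}. Our main step is to descend along $j$ rows at once, after making all $b_i>j$ very large and far apart. The descent is then square-integrable, and its exponents determine its parameter.

Section 2 treats Fourier coefficients and descents, and Section 3 treats exponents. In Section 4 we study one unramified component and reduce Theorem \ref{main} to a statement about descents, Theorem \ref{main2}. That statement is proved in Section 6, using the Eisenstein series of Section 5. Theorem \ref{sharp} is proved in Section 7, and the examples are in Section 8.

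\section{Fourier coefficients and descents}

Automorphic representations are taken in their smooth form, and may be finite sums of irreducible ones. Fix a non-trivial character $\mathbf e$ of $k\backslash\BA$, and put $\nu=|\det|$. For an isotropic subspace $X\subset V$, let $r_X\varphi$ be the constant term of $\varphi$ along the stabilizer of $X$, multiplied by $\delta^{-1/2}$ and restricted to $\GL(X)\times G(X^\perp/X)$. Let $\CW_X\varphi$ be its Whittaker coefficient in the variable $\GL(X)$. For $\Mp(V)$ the factor $\GL(X)$ is untwisted by the Weil index of $\mathbf e$. For even orthogonal groups both classes of maximal isotropic subspaces are used, and Satake parameters are taken up to the outer automorphism.

\subsection{Whittaker pairs}
A Whittaker pair $(H,y)$ consists of a rational semi-simple element $H\in\Fg$ and an element $y$ of the eigenspace $\Fg^H_{-2}$. Let $\kappa$ be the trace form. If $\exp A\mapsto\mathbf e(\kappa(y,A))$ is a character of a unipotent group $\exp\Fn$, we write $\varphi^{\Fn,y}$ for the corresponding period of $\varphi$, viewed as a function on $G(\BA)$. The coefficient $\CF_{H,y}$ is the period for $\Fn=\Fg^H_{>1}+\Fg^H_1\cap\Fg_y$. A space of functions \emph{supports} $y$, or the Jordan type of $y$, if $\CF_{h,y}$ is non-zero on it for a neutral element $h$. We use four known facts.

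\smallskip
(F1) \emph{Root exchange} (\cite[Section 7.1]{GRS11}). Let $\mathfrak r=\mathfrak c\oplus\mathfrak x\oplus\mathfrak x'$ be nilpotent with $[\mathfrak r,\mathfrak r]\subset\mathfrak c$. Suppose that $\kappa(y,[\cdot,\cdot])$ has radical $\mathfrak c$, and that $\mathfrak x,\mathfrak x'$ are isotropic and orthogonal to $y$. Then
\[
\varphi^{\mathfrak c+\mathfrak x',y}(g)=\int_{\mathfrak x'(\BA)}\varphi^{\mathfrak c+\mathfrak x,y}(\exp(A)g)\,dA .
\]
Let $L$ be a group that normalizes $\mathfrak c+\mathfrak x$ and $\mathfrak c+\mathfrak x'$ and fixes $\kappa(y,\cdot)|_{\mathfrak r}$. By the Dixmier--Malliavin lemma the integral can be absorbed into $\varphi$, and we get an equality of spaces of functions on $L(\BA)$:
\[
\{\varphi^{\mathfrak c+\mathfrak x',y}:\varphi\in\pi\}
=|{\det}_{\mathfrak x'}|\cdot\{\varphi^{\mathfrak c+\mathfrak x,y}:\varphi\in\pi\}.
\]
In the same way, if $\CF_{H,y}(\pi)\ne0$, then the period over any isotropic subspace between $\Fg^H_{>1}$ and $\Fg^H_{\ge1}$ is non-zero on $\pi$.

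\smallskip
(F2) Let $(h,y)$ be neutral, and let $Z$ be rational semi-simple and commute with $h$ and $y$. If $0\le t\le t'$ and $\CF_{h+t'Z,y}(\pi)\ne0$, then $\CF_{h+tZ,y}(\pi)\ne0$ (\cite[Theorem C]{GGS17}, \cite[Section 1.2]{GGKPS22}).

\smallskip
(F3) If moreover the type of $y$ lies in $\Fp^m(\pi)$, then the non-trivial Fourier modes that appear as $t$ increases all vanish. So the coefficients for small $t>0$ and for large $t$ are related by root exchanges alone, in which the subspaces $\mathfrak x'$ add up to $\Fg^h_{\ge2}\cap\Fg^Z_{<0}$ (\cite[Algorithm A and Theorem B]{GGKPS22}).

\smallskip
(F4) Let $\ep=1$, let $c$ be not good, and let $q_1<c$. If $\pi$ supports $[c,c]\cup q$, then it supports $[c+1,c-1]\cup q$. This is a case of the raising theorem \cite[Corollary 6.6]{JLS16}.

\smallskip
Let $V=Y\oplus V_0\oplus Y^*$ with $Y$ isotropic of dimension $c$, and let $Z$ act on the three summands by $1,0,-1$. Let $y=y_Y+y_0$, where $y_Y$ is a principal nilpotent element of $\mathfrak{gl}(Y)$ and $y_0\in\Fg(V_0)$ has type $q$. For large $t$, the coefficient $\CF_{h+tZ,y}$ is $\delta^{1/2}\CW_Y$ followed by the neutral coefficient of $y_0$. Hence (F2) gives
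\begin{equation}\label{levi}
\CW_Y\pi\text{ supports }y_0\quad\Longrightarrow\quad
\CF_{h+tZ,y}(\pi)\ne0\text{ for all }t\ge0.
\end{equation}
In particular $\pi$ then supports $y$, which has type $[c,c]\cup q$.

\subsection{Descents}
Let $V=U\perp V'$, and let $(e,h,u)$ be an $\mathfrak{sl}_2$-triple in $\Fg(U)$ such that $u$ has $j\ge1$ Jordan blocks on $U$, of sizes $p_1\ge\cdots\ge p_j$. Let $U_a$ be the eigenspaces of $h$. We have $\Fg=\Fg(U)\oplus(U\otimes V')\oplus\Fg(V')$. The group $R=\exp\Fg^h_{\ge1}$ maps to the Heisenberg group of $\Fg^h_1=\Fg(U)_1\oplus(U_1\otimes V')$. The \emph{descent} $\CD_u\pi$ is the space of functions
\[
g\mapsto\int_{R(k)\backslash R(\BA)}\varphi(rg)\overline{\theta(rg)}\,dr .
\]
Here $\varphi\in\pi$, the function $\theta$ is a theta series with central character given by $u$, and the map is extended to the completed tensor product. These functions are smooth and of uniform moderate growth on a group $G'=G(V')$, whose invariant $\ep$ is $\ep+j$ modulo $2$.

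If $V$ is symplectic, the Weil representation twists the general linear factors of the Levi subgroups of $G'$ by a quadratic character $\mu_U$. It is attached to the determinant of the quadratic space $U_1$, times a constant depending only on $G$ and the type of $u$. In this case put $\chi_U=\mu_U$. If $V$ is quadratic, put $\mu_U=1$, and for $\dim V'$ even let $\chi_U$ be the discriminant character of $V'$.

The following deformation is adapted from \cite{GRS03} and \cite{GGS17}. Let $(H',u')$ be a Whittaker pair in $\Fg(V')$, with eigenspaces $V'_\lambda$ for integers $\lambda$. Put $\Fn'=\Fg(V')^{H'}_{\ge2}$ and
\[
\Fq_t=\Fg(U)_{\ge2}\oplus\Fn'\oplus\bigoplus_{a+t\lambda>1}U_a\otimes V'_\lambda\qquad(0<t<1).
\]
Suppose that $a+t\lambda\ge1$ and $a'+t\lambda'\ge1$. The bracket of $U_a\otimes V'_\lambda$ with $U_{a'}\otimes V'_{\lambda'}$ has a component in $\Fg(U)$ only if $\lambda+\lambda'=0$, and then $a+a'\ge2$. It has a component in $\Fg(V')$ only if $a+a'=0$, and then $\lambda+\lambda'>2$. So $\Fq_t$ is a nilpotent algebra on which $u+u'$ defines a character. It has two further properties.

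\smallskip
(D1) For small $t$ we have $\Fq_t=\Fg^h_{\ge2}\oplus(U_1\otimes V'_{>0})\oplus\Fn'$. Unfold $\theta$ in the mixed model of $U_1\otimes V'_{>0}$, and absorb the resulting integral over $(U_1\otimes V'_{<0})(\BA)$ into $\varphi$ as in (F1). We find that, on the stabilizer of $V'_{>0}$, the $(\Fn',u')$-periods of $\CD_u\pi$ are exactly the integrals of the $\Fq_t$-periods of $\pi$ against the theta series of $\Fg(U)_1\oplus(U_1\otimes V'_0)$, multiplied by the character $\mu_U\nu^{-\dim U_1/2}$ of $\GL(V'_{>0})$. In particular the two periods vanish together.

\smallskip
(D2) As the parameter increases through $t$, the summands with $a+t\lambda=1$ enter if $\lambda>0$ and leave if $\lambda<0$. An entering summand $U_a\otimes V'_\lambda$ pairs with $U_{2-a}\otimes V'_{-\lambda}$ through $u:U_a\to U_{a-2}$, which is onto because $a\le0$. So the passage consists of a root exchange that brings in $eU_{a-2}\otimes V'_\lambda$, followed by integration along $(U_a\cap\ker u)\otimes V'_\lambda$. The last space is zero unless $t\lambda=1-a$ is one of the $p_i$.

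\begin{prop}\label{compose}
{\rm(1)} If $\pi$ supports $u+u'$ and the blocks of $u'$ have size at most $p_j$, then $\CD_u\pi$ supports $u'$.

{\rm(2)} Let $c=\dim Y\ge2$ be not good, and suppose that $\CW_Y\pi$ supports a partition $q$ with $q_1\le c$. Then $\CD_u\pi$ supports $[c+1]\cup q$ for some $u$ with a single block of size $c-1$.
\end{prop}

\begin{proof}
(1) Take $H'$ neutral and put $H=h+H'$. For $t$ close to $1$, the algebra $\Fq_t$ is isotropic and lies between $\Fg^H_{>1}$ and $\Fg^H_{\ge1}$, so its period is non-zero. Since always $t\lambda<p_j$, only root exchanges occur in (D2). Now apply (D1).

(2) Let $y$ be as in \eqref{levi}, with neutral element $h_y$, and put $H=h_y+Z$. Then $\CF_{H,y}(\pi)\ne0$. The $(c-2)$-eigenspace of $H$ in $Y\oplus Y^*$ is a hyperbolic plane for the quadratic form $\langle z,y^{c-2}z\rangle$. Choose an anisotropic $z$ in it, and let $U$ be spanned by $z,yz,\dots,y^{c-2}z$. This space is non-degenerate and $H$-stable. We have $y=u+u'+u''$, with $u\in\Fg(U)$ a single block, $u'\in\Fg(V')$, and $u''\in U_{c-2}\otimes V'_{-c}$. The image under $y$ of the $c$-eigenline is an isotropic line of the plane, hence different from $kz$. So $u'$ has type $[c+1]\cup q$, and $H$ restricts to neutral elements for $u$ and $u'$.

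As in (1), the $(\Fq_t,y)$-period of $\pi$ is non-zero for $t$ close to $1$. The only integration in (D2) occurs at the last critical value $t=1-1/c$, along the line $U_{2-c}\otimes V'_c$. The $(\Fq_t,y)$-period is the Fourier mode along this line that corresponds to $u''$. So the period before this integration is non-zero, and we conclude as in (1).
\end{proof}

For nilpotent $y$, the $j$-th partial sum $s_j(y)$ of its type is the largest dimension of a $k[y]$-submodule generated by $j$ vectors.

\begin{prop}\label{commute}
Suppose that the $(\Fg^H_{\ge2},y)$-period of $\pi$ vanishes for every Whittaker pair $(H,y)$ with $s_j(y)\ge\dim U+2$. Then for every isotropic $X\subset V'$,
\[
r_X(\CD_u\pi)=\mu_U\nu^{j/2}\cdot\CD_u(r_X\pi).
\]
Here the character is on $\GL(X)$, and on the right $\CD_u$ acts in the second variable.
\end{prop}

\begin{proof}
Let $Z$ be $1$ on $X$, $-1$ on a dual isotropic subspace $X^*\subset V'$, and $0$ on their orthogonal complement. Take $u'=0$ and $H'=TZ$ with $T$ large. At $t=i/T$ the integration in (D2) is along $(U_{1-i}\cap\ker u)\otimes X$. A non-trivial Fourier mode there is a period with character $y=u+u''$, where $0\ne u''\in(U_{i-1}\cap\ker e)\otimes X^*$. Put $H=h+(i+1)Z$. Then $(H,y)$ is a Whittaker pair, and the algebra of this period contains $\Fg^H_{\ge2}$.

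Choose $x\in X$ with $z_1=u''x\ne0$, and complete $z_1$ to a homogeneous basis $z_1,\dots,z_j$ of $U\cap\ker e$. The $k[y]$-module generated by $x,z_2,\dots,z_j$ contains $x$, $U$ and the non-zero subspace $u''U$ of $X^*$. So $s_j(y)\ge\dim U+2$, and the mode vanishes.

Thus only root exchanges occur. For $t$ close to $1$, the $\Fq_t$-period is the constant term along the stabilizer of $X$, followed by the neutral coefficient of $u$ on the Levi subgroup. Apply (F1) with $L$ the centralizer of $Z$ in $R\rtimes G'$, and then (D1). The normalizations of the two constant terms differ by $\nu^{\dim U/2}$, so the total exponent of $\nu$ is
\[
\half\dim U-\dim U_{\ge2}-\half\dim U_1=\half(\dim U_0+\dim U_1)=j/2 .\qedhere
\]
\end{proof}

\section{Exponents of the discrete spectrum}

A \emph{letter} is a cuspidal representation $\tau\nu^x$ of some $\GL_a(\BA)$, with $\tau$ unitary and $x$ real. It has degree $a$, exponent $x$ and weight $ax$. Degrees and weights of sequences of letters are defined by addition. A \emph{segment} is a sequence $\tau[x,y]=(\tau\nu^x,\tau\nu^{x+1},\dots,\tau\nu^y)$, and its centre is $(x+y)/2$.

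Descents are not known in advance to consist of automorphic forms. So let $\CV$ be a $G(\BA)$-stable space of smooth functions of uniform moderate growth on $G(k)\backslash G(\BA)$. We say that $\CV$ has \emph{finite type} if each $r_X\CV$ is killed by an ideal of finite codimension in the centre of the enveloping algebra of $\GL(X)$. Given a sequence $w$ of letters, take the normalized constant term of $\CV$ along a flag with the degrees of $w$, take its generalized cuspidal component of type $w$ in the general linear variables, and fix these variables. The resulting functions span a space $\CV_w$ of finite type on a smaller group. We call $w$ a \emph{word} of $\CV$ if $\CV_w\ne0$. Note that $\CV_{ww'}=(\CV_w)_{w'}$.

Let $\supp(\tau,b)$ be the multiset $\tau[-\frac{b-1}2,\frac{b-1}2]$, which is empty for $b=0$. The map $\supp$ extends injectively to virtual parameters, that is, to integral combinations of pairs $(\tau,b)$ with $\tau$ self-dual. We say that $\CV$ \emph{has parameter} $\psi$ if
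\[
w+w^\vee+\supp\psi_\sigma=\supp\psi
\]
whenever $\CV_w$ is not orthogonal to a cuspidal representation $\sigma$, with parameter $\psi_\sigma$. For automorphic forms this is the usual condition on Satake parameters, by \cite{JS81}.

\begin{lem}\label{order}
If $\lambda(\CV_w)\ne0$ for a continuous linear form $\lambda$, then the same holds for a rearrangement of $w$ that is a concatenation of segments with non-increasing centres.
\end{lem}

\begin{proof}
Applying $\lambda$ to $r_X\CV$ gives a space of automorphic forms on $\GL(X)$. To each rearrangement of $w$ occurring in it, attach the polygon through the points (degree, weight) of its initial parts. Choose one whose concave envelope is maximal and, subject to this, has the most vertices on the envelope. Cut it into blocks at these vertices. The slopes of the blocks are non-increasing. In the constant term along the corresponding parabolic subgroup, take the component with the cuspidal supports of the blocks. By our choice, every ordering of a block occurring in this component lies strictly below the envelope, apart from its end points. So the component is square-integrable modulo the centre (\cite[I.4.11]{MW95}), and each block is a segment by \cite{MW89}.
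\end{proof}

We call $\CV$ \emph{discrete} if it lies in the discrete spectrum. All non-empty words of a discrete automorphic representation have negative weight (\cite[I.4.11]{MW95}). By Lemma \ref{order}, each is therefore a union of segments with negative centres.

\begin{lem}\label{L2}
Let $\CV\ne0$ have finite type.
\begin{enumerate}
\item If every segment that is a word of $\CV$ has negative centre, then $\CV$ is discrete.
\item Suppose that $\CV$ has a virtual parameter $\psi$, and that no segment with positive centre is a word of $\CV$. Then $\psi$ is effective. If it is multiplicity free, then $\CV$ is discrete.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{order}, all non-empty words have negative weight. On a Siegel set, let $t_\alpha$ be the values of the simple roots. Suppose that $F\in\CV$ and its derivatives are $O(\delta_0^{1/2}\prod t_\alpha^{n_\alpha})$. Fix $\alpha$, with maximal parabolic subgroup $P$. By \cite[I.2.10]{MW95}, $F-F_P$ satisfies the same bound with $n_\alpha$ arbitrarily negative. As a function of $t_\alpha$, the function $\delta_0^{-1/2}F_P$ lies in a fixed finite-dimensional space of exponential polynomials with negative exponents, so it is controlled by its values on a compact interval. Hence $n_\alpha$ can be made negative without changing the other exponents. Doing this for each $\alpha$ shows that $F$ is a smooth vector of $L^2$.

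Decompose $F=\sum F_{\mathfrak X}$ according to cuspidal data (\cite[II.2.4]{MW95}). The cuspidal components of $F$ that belong to $\mathfrak X$ are killed by an ideal of finite codimension in the centre of the enveloping algebra of $G$. The same is then true of $F_{\mathfrak X}$, which is thus a square-integrable automorphic form.

(2) All words have weight at most $0$. Let $w$ be a word of weight $0$ and of maximal degree, possibly empty. By Lemma \ref{order} it is a union of segments with centre $0$, say $w=\supp\psi_1$. By (1), $\CV_w$ is discrete. So $\psi=2\psi_1+\psi_0$ with $\psi_0$ a discrete parameter, and both assertions follow.
\end{proof}

The sum $\sum F_{\mathfrak X}$ converges locally uniformly. So every word of a discrete $\CV$, and every partition that it supports, already occurs in one of its irreducible components.

\begin{lem}\label{first}
Let $\pi\in\Pi_\psi(G)$.
\begin{enumerate}
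\item A word with one letter is of the form $\rho=\tau\nu^{-x}$, with $x>0$ and $(\tau,2x+1)\in\psi$. If $(\tau,2x-1)\notin\psi$, then $\pi_\rho$ is discrete and the $\rho$-component of the constant term has no logarithmic terms.
\item If $\tau[-x,y]$ is a word of $\pi$, then either $y<0$, or $y\le x'$ for some $(\tau,2x'+1)\in\psi$ with $x'<x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) All exponents are half-integers, and $x>0$. Suppose that $\tau'[x',y']$ is a word of $\pi_\rho$ with $x'+y'\ge1$. Together with $\rho$ it is a union of segments with negative centres. The one containing $\tau'\nu^{y'}$ begins at an exponent at least $x'-1$, which is a contradiction. So Lemma \ref{L2}(2) applies to $\pi_\rho$, whose parameter is $\psi-(\tau,2x+1)+(\tau,2x-1)$.

It remains to exclude logarithms. On the $\rho$-component, the Casimir operator of $G$ acts as $\Omega'+\gamma D^2+\gamma'$, with constants $\gamma\ne0$ and $\gamma'$. Here $D$ is differentiation along the split centre and $\Omega'$ is the Casimir operator of its complement in the Levi subgroup. If $\pi_\rho$ is discrete, $\Omega'$ is semi-simple. Then $D^2$ is semi-simple, and so is $D$, since $x\ne0$.

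(2) Remove the letters one at a time, using (1), as long as the remaining space is discrete. If $y\ge0$, this process stops before the letters with non-negative exponent. It stops at a space whose parameter contains some $(\tau,2x'+1)$ twice, with $x'<x$. This space has the word $\tau[-x',y]$, whose centre is not positive by the proof of (1).
\end{proof}

\section{Unramified components and reduction of the main theorem}

\subsection{Bounds from one place}
The first part of the next lemma is the bound of \cite{JL21}. We include a proof, since we need it for more groups and periods.

\begin{lem}\label{local}
Let $\pi\in\Pi_\psi(G)$, let $(H,y)$ be a Whittaker pair, and let $j\ge1$.
\begin{enumerate}
\item If the $(\Fg^H_{\ge2},y)$-period is non-zero on $\pi$, then $s_j(y)\le C_j+\ep$.
\item Suppose that no $b_i$ equals $j+1$, and let $\rho$ be a letter of exponent at least $-\frac{j-1}2$. If such a period is non-zero on $\pi_\rho$, then $s_j(y)\le C_j+\ep-2$.
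\item Let $\dim Y=c_1-m$ with $m\ge1$. If a character of absolute value $|t|^d$ of the centre of $\GL(Y)$ occurs in $\CW_Y\pi$, then $d>-\half(N-c_1+m)$.
\end{enumerate}
\end{lem}

\begin{proof}
As in \cite{JL21}, choose a finite place $v\nmid2$ where $G$ splits, all data are unramified, and all $\omega_{\tau_i}$ are trivial. Then $\psi_v$ is a sum of pairs $(\xi,b)+(\xi^{-1},b)$ and of terms $(1,b)$ with $b\not\equiv\ep$. The exponents of the characters $\xi$ lie in $(-\half,\half)$ by \cite{JS81}. We realize $\pi_v$ as the unramified subquotient of a representation
\[
I=\xi_1({\det}_{k_1})\times\cdots\times\xi_l({\det}_{k_l})\rtimes\sigma_0
\]
that depends on $j$. Each pair gives a block $\xi(\det_b)$. Match the terms $(1,b)$ with $b>j$ among themselves, and those with $b\le j$ among themselves. A matched couple $b,b'$ gives the character $\nu^{(b-b')/4}$ of $\GL_{(b+b')/2}$. An unmatched $b\le j$ gives a character of $\GL_{\lfloor b/2\rfloor}$, formed by its negative exponents. On the remaining space $V_0$, which accounts for an unmatched $b>j$ if there is one, $\sigma_0$ is the trivial representation, or the even Weil representation for $\Mp$. Put $\iota=1$ if $G$ is metaplectic and $V_0\ne0$, and $\iota=0$ otherwise. For each of the four kinds of groups, counting gives
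\begin{equation}\label{count}
2\sum_i\min(k_i,j)+\min(\dim V_0,j)+\iota\le C_j+\ep .
\end{equation}

(1) Put $\Fn=\Fg^H_{\ge2}$. The twisted Jacquet module of $I$ for $(\Fn,y)$ is non-zero. By the localization principle (\cite[Section 6]{BZ76}), after conjugating the inducing parabolic subalgebra $\Fq$, the inducing representation has a non-zero twisted Jacquet module for $(\Fn\cap\Fq,y)$. If $\sigma_0$ is trivial, $y$ vanishes on $\Fn\cap\Fq$. If $\sigma_0$ is a Weil representation, $y$ agrees on $\Fn\cap\Fq$ with an element of $\Fg(V_0)$ of rank at most one. To see this, localize in the Schr\"odinger model of a Lagrangian $\Lambda$ stable under $\Fn\cap\Fq$. This gives $z\in V_0$ such that $\kappa(y,A)$ is a fixed multiple of $\langle z,Az\rangle$ whenever $Az\in\Lambda$. After changing $z$ by an element of $\Lambda$, this holds for all $A$.

So $y+\Fn^\perp=y+\Fg^H_{>-2}$ contains an element $y'\in\Fq$ whose image in the Levi algebra lies in $\Fg(V_0)$ and has rank at most $\iota$. Since $s_j$ is subadditive in exact sequences, $s_j(y')$ is at most the left side of \eqref{count}. Contracting by $H$ shows that $y$ is in the closure of the geometric orbit of $y'$. This proves (1).

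(2) By the geometric lemma, a Jacquet module of $I$ along a maximal parabolic subgroup is filtered by representations $\rho'\otimes I'$. Here $I'$ has the same form as $I$, with the blocks and $V_0$ shortened, and $\rho'$ is induced from the characters given by the removed pieces. A piece removed from $V_0$ or from a block with $k_i>j$ begins with $\xi\nu^{-(b-1)/2}$, for a summand $(\xi,b)$ of $\psi_v$ with $b>j$. As $b\ge j+2$, this exponent is less than $-j/2$, whereas the exponents of $\rho_v$ exceed $-j/2$. So if $\rho_v$ occurs in $\rho'$, only blocks with $k_i\le j$ have been shortened. Then the left side of \eqref{count} drops by at least $2$, and we apply the proof of (1) to $I'$.

(3) Form $I$ with $j=0$. If $\rho'$ is generic, each removed piece has length at most one. So the cuspidal support of $\rho'$ consists of all but $m$ of the $c_1$ characters $\xi\nu^{-(b-1)/2}$. Their exponents are less than $\half$ and add up to $-\half(N-c_1)$.
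\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{reduction}
Let $M_j$ be the largest integer at most $C_j+\ep$ that is congruent modulo $2$ to a sum of $j$ good integers, and put $M_0=0$. Put
\[
\psi^{(j)}=\boxplus_{b_i>j}(\tau_i,b_i-j).
\]
Its degree $N-C_j$ is even if $j\not\equiv\ep$, and is congruent to $c_j$ if $j\equiv\ep$. It follows that $M_j=C_j+\ep$ if $j\equiv\ep$ and $j$ is not critical, and that $M_j=C_j+\ep-1$ otherwise. It also follows that, when $u$ has $j$ blocks and $\dim U=M_j$, the parameters of $G'$ have degree $\deg\psi^{(j)}+1$ if $j$ is critical, and $\deg\psi^{(j)}$ otherwise.

Theorem \ref{main} is a consequence of the following more precise statement, which is proved in Section 6.

\begin{thm}\label{main2}
Let $\pi\in\Pi_\psi(G)$. Suppose that $u$ has $j$ blocks, $\dim U=M_j$ and $\CD_u\pi\ne0$. Then $\CD_u\pi$ has finite type, and the following hold.
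\begin{enumerate}
\item If $j$ is not critical, $\CD_u\pi$ has parameter $\psi^{(j)}\otimes\mu_U$.
\item If $j$ is critical, put $\chi=\chi_U\prod_{b_i>j}\omega_{\tau_i}$. Then $\CD_u\pi$ has parameter $(\psi^{(j)}\boxplus(\chi,1))\otimes\mu_U$, and $L(\half,\phi_j\otimes\chi)\ne0$.
\item If $j=1$ and the parameter is multiplicity free, $\CD_u\pi$ is discrete.
\end{enumerate}
\end{thm}

Put $M^\flat_j=M_j-2$ at obstructed levels and $M^\flat_j=M_j$ elsewhere, and let $\ell_j=M^\flat_j-M^\flat_{j-1}$. If $\ep=0$ then $\ell_1=c_1-1$. For $j\ge1$ with $j\equiv\ep$,
\begin{equation}\label{rows}
(\ell_j,\ell_{j+1})=
\begin{cases}
(c_j+1,\ c_{j+1}-1)&j\text{ not critical},\\
(c_j,\ c_{j+1})&j\text{ critical and not obstructed},\\
(c_j-2,\ c_{j+1}+2)&j\text{ obstructed}.
\end{cases}
\end{equation}
All $\ell_j$ are good. The sequence is non-increasing except at disjoint adjacent pairs $(n-1,n+1)$. Replacing these by $(n,n)$ gives a partition $\ell^*$ of type $G$ with $s_j(\ell^*)\ge M_j^\flat$.

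Let $p$ be of type $G$, extended by zeros. Call $j$ a \emph{cut} of $p$ if $s_j(p)\equiv M_j\pmod2$. If $j$ is not a cut, then $p_j=p_{j+1}$ and both $j\pm1$ are cuts. Since $s_j(\ell^*)$ is concave in $j$, we get
\begin{equation}\label{cuts}
s_j(p)\le M_j^\flat\text{ at all cuts }j\quad\Longrightarrow\quad p\le\ell^* .
\end{equation}
With $M_j$ in place of $M_j^\flat$, the same construction gives a partition satisfying \eqref{JL}, and it is $\eta(\psi)$ by \eqref{cuts}. Comparing the last two lines of \eqref{rows}, we see that $\ell^*=\eta^\flat(\psi)$.

Now let $p\in\Fp(\pi)$, and let $j$ be a cut. By Lemma \ref{local}(1), $s_j(p)\le M_j$. Suppose that $j$ is obstructed and that equality holds. Then $p_j>0$, because $s_{j-1}(p)\le C_j+\ep-c_j$ and $c_j\ge2$. A supported element of type $p$ splits as an orthogonal sum $u+u'$, where $u$ carries the first $j$ parts. By Proposition \ref{compose}(1), $\CD_u\pi\ne0$, which contradicts Theorem \ref{main2}(2). So $s_j(p)\le M_j^\flat$ at all cuts, and \eqref{cuts} proves Theorem \ref{main}.\qed

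\section{Residues of Eisenstein series}

Let $\pi$ be a discrete automorphic representation of $G(V_1)$ with parameter $\psi$, and let $\tau$ be a self-dual cuspidal representation of $\GL_a(\BA)$. Put $V=X\oplus V_1\oplus X^*$ with $\dim X=a$. Let $P$ be the stabilizer of $X^*$, and let $\bar N$ be the unipotent radical of the stabilizer of $X$. We consider the Eisenstein series $E(f,s)$ attached to holomorphic smooth sections $f_s$ of the representation $\tau\nu^s\rtimes\pi$ induced from $P$ (\cite{MW95}, \cite{La08}, \cite{BL24}).

Given $\varphi_\tau\in\tau$, $\varphi\in\pi$, a large $S$ and $\beta\in C_c^\infty(\bar N(k_S))$, there is a section that is spherical outside $S$, is supported in $P\bar N$ at $S$, and satisfies $f_s(\bar n)=\beta(\bar n)\,\varphi_\tau\otimes\varphi$ on $\bar N(k_S)$. We call it an \emph{open cell section}.

For isotropic $Y$, the constant term $r_YE(f,s)$ is a sum of three Eisenstein series built from constant terms of $\pi$. In the first, $\tau\nu^s$ goes into $\GL(Y)$. In the second it goes into $G(Y^\perp/Y)$. In the third, $\tau\nu^{-s}$ goes into $\GL(Y)$. So each word of $E(f,s)$ is a word of $\pi$ or arises from one by inserting $\tau\nu^{\pm s}$. The terms with $\tau\nu^s$ in the first position are constant terms of $f_s$, and are holomorphic.

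\begin{lem}\label{residue}
Let $b\ge0$, and suppose that $\Psi=\psi-(\tau,b)+(\tau,b+2)$ is a discrete parameter. Then $E(f,s)$ has at most a simple pole at $x=\frac{b+1}2$, and its residue is square-integrable with parameter $\Psi$.
\end{lem}

\begin{proof}
The coefficients of the polar parts have parameter $\Psi$. Suppose that one of them has as a word a segment with end exponents $x'\le y'$ and $x'+y'\ge1$. Its weight is positive, so it contains the inserted letter $\tau\nu^x$, and not in the first position. Deleting this letter leaves a non-empty word of $\pi$, which is a union of segments with negative centres. This is impossible if $y'>x$, since the segment containing $y'$ would lie in $[x+1,y']$. It is impossible if $y'=x$, since $x'+y'-1\ge0$. So all polar coefficients are square-integrable by Lemma \ref{L2}(2).

In particular the Casimir operator acts semi-simply on them. We may assume $\pi$ irreducible. Then the eigenvalue on $E(f,s)$ is $\gamma s^2+\gamma'$ with $\gamma\ne0$, and its derivative at $x$ is non-zero. So the pole is at most simple.
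\end{proof}

\subsection{Raising a summand}
Let $\varphi$ be a square-integrable automorphic form with parameter $\psi$ on $G(Y\oplus V_0\oplus Y^*)$. Let $J$ be a set of summands $(\tau',b')$ of $\psi$ with $b'\ge2$, and let $\Sigma_J$ be the set of letters $\tau'\nu^{-(b'-1)/2}$. Assume that $\deg\Sigma_J=\dim Y$. Let $W_J$ be the normalized spherical Whittaker function on $\GL(Y)(\BA^S)$ with the Satake parameters of $\Sigma_J$. We say that $\varphi$ is \emph{marked by $J$, with base} $\varphi_0\ne0$, if for large $S$
\begin{equation}\label{marked}
\CW_Y\varphi(m,g)=W_J(m)\varphi_0(g)\qquad(m\in\GL(Y)(\BA^S),\ g\in G(V_0)(\BA)).
\end{equation}
Every non-zero $\varphi$ is marked by the empty set, with base $\varphi$. Since $\varphi$ and $W_J$ are Hecke eigenfunctions, so is $\varphi_0$. Its parameter is obtained from $\psi$ by lowering $b'$ by $2$ in the summands of $J$. If $\varphi$ generates $\Pi$, then \eqref{marked} and \cite{JS81} show that for a continuous linear form $\lambda$,
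\begin{equation}\label{markedword}
\lambda(\varphi_0)\ne0\quad\Longrightarrow\quad
\lambda(\Pi_w)\ne0\text{ for some ordering $w$ of }\Sigma_J .
\end{equation}

\begin{prop}\label{raise}
Let $\varphi$ be marked by $J$. Let $(\tau,b)$ be a summand of $\psi$ outside $J$, or let $b=0$, and suppose that $\Psi=\psi-(\tau,b)+(\tau,b+2)$ is a discrete parameter. Suppose that every summand $(\tau',b')\notin J$ of $\psi$ satisfies either $b'\le b$, or $b'=b+1$ and $L(\half,\tau\times\tau')\ne0$. Then there is a form with parameter $\Psi$ that is marked by $J\cup\{(\tau,b+2)\}$ and has the same base.
\end{prop}

\begin{proof}
Let $f$ be an open cell section built on $\varphi$. Compute $\CW_{X+Y}E(f,s)$ with a flag passing through $X$. For $\operatorname{Re}s\gg0$ and at the points considered in \eqref{marked}, only the cell $P\bar N$ contributes, because of the support of $f$ at $S$. The coefficient unfolds to the integral over $\bar N(\BA)$, against the Whittaker character, of the function obtained from $f_s$ by taking the Whittaker coefficient on $\tau$ and $\CW_Y$ on $\pi$. We choose $\beta$ and $\varphi_\tau$ so that the places in $S$ contribute the factor $1$.

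Outside $S$, first integrate over the intersection of $\bar N$ with the unipotent radical of the stabilizer of $X+Y$. This is an intertwining operator on a spherical vector. What remains is a Jacquet integral on $\GL(X+Y)$ for $\Sigma_J\times\tau\nu^{-s}$. The formulas of Gindikin--Karpelevich and Casselman--Shalika give $\mathcal L(s)W_s(m)\varphi_0(g)$. Here $W_s$ is the normalized spherical Whittaker function of $\Sigma_J\times\tau\nu^{-s}$, and
\begin{multline*}
\mathcal L(s)=\frac{L^S(2s,\tau,\mathrm R)}{L^S(2s+1,\tau,\mathrm R)}\cdot
\frac{L^S(s,\tau\times\varphi_0)}{L^S(s+1,\tau\times\varphi_0)}\\
\cdot\frac{L^S(s,\tau\times\Sigma_J^\vee)}{L^S(s+1,\tau\times\Sigma_J^\vee)}\cdot
\frac1{L^S(s+1,\tau\times\Sigma_J)},
\end{multline*}
with $\mathrm R=\wedge^2$ if $\ep=0$ and $\mathrm R=\mathrm{Sym}^2$ if $\ep=1$. The numerators coming from $J$ cancel, leaving
\[
\mathcal L(s)=\frac{L^S(2s,\tau,\mathrm R)}{L^S(2s+1,\tau,\mathrm R)}\cdot
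\frac{\prod_{(\tau',b')\in\psi\setminus J}L^S(s-\frac{b'-1}2,\tau\times\tau')}
{\prod_{(\tau',b')\in\psi}L^S(s+\frac{b'+1}2,\tau\times\tau')} .
\]
At $s=\frac{b+1}2$ the denominators converge absolutely. The arguments in the numerator are at least $1$, where there are no zeros (\cite{JS81}, \cite{Sh81}), except for the central values that we assumed to be non-zero. There is a pole, from the summand $(\tau,b)$ if $b>0$ and from $L^S(2s,\tau,\mathrm R)$ if $b=0$. By Lemma \ref{residue}, a multiple of the residue of $E(f,s)$ is the required form.
\end{proof}

To \emph{raise} a collection of pairs $(\tau,b)$ means to apply Proposition \ref{raise} to them in order of decreasing $b$, starting from the empty marking. This is always possible if no summand outside the collection has a larger $b$ than a pair inside it.

\subsection{A central value}

\begin{prop}\label{central}
Let $\ep=0$, let $\tau$ be of symplectic type and degree $a$, and let $\Psi=\psi_0\boxplus(\tau,2)$. Suppose that $(\chi,1)\in\psi_0$ for a character $\chi$, and that the integers $b$ of the summands of $\psi_0$ differ pairwise by at least $4a$. If some $\Pi\in\Pi_\Psi(G)$ has the word $\tau\nu^{-1/2}$, then $L(\half,\tau\otimes\chi)\ne0$.
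\end{prop}

\begin{proof}
By Lemma \ref{first}(1), $\Pi_{\tau\nu^{-1/2}}$ is discrete with parameter $\psi_0$. Let $\pi_0$ be an irreducible component. By Lemmas \ref{first}(2) and \ref{order}, its non-empty words have weight at most $-a$.

\emph{Step 1: the series $E_0$ induced from $\tau\nu^s\otimes\pi_0$ has a pole at $\half$.}
Let $\varphi$ be any square-integrable form with parameter $\Psi$. Let $\varphi_-$ be the $\tau\nu^{-1/2}$-component of its constant term along $P$, which has no logarithms. We claim that
\begin{equation}\label{adjoint}
\langle\Res_{s=1/2}E_0(f,s),\varphi\rangle=\gamma\,\langle f_{1/2},\varphi_-\rangle
\end{equation}
with a constant $\gamma\ne0$.

By Arthur's inversion formula for truncation (\cite[Lemma 1.5]{Ar80}), the inner product $\langle E_0(f,s),\varphi\rangle$ is the sum, over standard parabolic subgroups $Q$, of the integrals of $\Lambda^{T,Q}E_0(f,s)\cdot\overline{\varphi_Q}$ over the translate by $T$ of the positive chamber of $Q$. The exponent along an edge of this chamber is the weight of a word of $E_0(f,s)$ plus the weight of a word of $\varphi$. For $0<\operatorname{Re}s<1$, the only non-empty word of $E_0(f,s)$ with non-negative weight is the single letter $\tau\nu^s$. Words of $\varphi$ of degree $a$ have weight at most $-a/2$. So the inner product converges for $0<\operatorname{Re}s<\half$. It vanishes there, as one sees from the Casimir operator.

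Separate from the sum the contribution of $f_s$ to the terms with $Q\subset P$. The rest converges locally uniformly in a punctured neighbourhood of $\half$, and its residue is the left side of \eqref{adjoint}. In the separated part, integrate first along the centre of $\GL_a$. The only pole at $\half$ comes from $\varphi_-$ and is that of $\int^\infty e^{a(s-1/2)t}dt$. The remaining sum over $Q$ is the inversion formula on the Levi subgroup of $P$, and gives $\langle f_{1/2},\varphi_-\rangle$. The two residues add up to zero, which proves \eqref{adjoint}.

Choose $\varphi\in\Pi$ and $\varphi_\tau\otimes\varphi_0\in\tau\otimes\pi_0$ that pairs non-trivially with $\varphi_-$ at the identity. For any large $S$, let $f^0$ be the open cell section with $\beta=\beta_0\ge0$ concentrated near the identity. By \eqref{adjoint}, the residue $F_0$ of $E_0(f^0,s)$ is non-zero. By \eqref{adjoint} with $\varphi=F_0$, it has the word $\tau\nu^{-1/2}$.

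\emph{Step 2: passage to a larger group.}
Raise all summands of $\psi_0$, with base $\varphi_0$. We get a marked form $\varphi_1$, generating $\pi_1$. The set $\Sigma_J$ consists of $\chi\nu^{-1}$ and of letters with exponents at most $-5$, which differ pairwise by at least $4$. Let $E_1(f,s)$ be induced from $\tau\nu^s\otimes\pi_1$. Here $f$ is an open cell section built on $\varphi_\tau\otimes\varphi_1$, with $\beta$ chosen so that its integral along $\exp(X\otimes Y)$ restricts to $\beta_0$.

The second of the three terms of $r_YE_1(f,s)$ is the Eisenstein series of the integral of $r_Yf_s$ along $\exp(X\otimes Y)$. Its Whittaker coefficient on $\GL(Y)(\BA^S)$ is therefore
\[
\frac{L^S(s,\tau\times\Sigma_J^\vee)}{L^S(s+1,\tau\times\Sigma_J^\vee)}\,W_J(m)\,E_0(f^0,s)(g).
\]
The ratio is finite and non-zero at $\half$. The other two terms cannot cancel the residue, since their cuspidal supports on $\GL(Y)$ contain $\tau\nu^{\pm1/2}$. So the residue of $E_1(f,s)$ has a word consisting of an ordering of $\Sigma_J$ followed by $\tau\nu^{-1/2}$. Apply Lemma \ref{order} to the ordering of $\Sigma_J$, and then to everything after the first letter. We find that the residue has the word $(\chi\nu^{-1},\tau\nu^{-1/2})$.

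\emph{Step 3: conclusion.}
Let $A(s)$ and $B(s)$ be the components of the constant terms of $E_1(f,s)$ for the words $(\chi\nu^{-1},\tau\nu^{-s})$ and $(\tau\nu^{-s},\chi\nu^{-1})$. By Lemma \ref{first}(1), neither word specializes at $s=\half$ to a word of $\pi_1$, and the letter $\chi\nu^{-1}$ of $\pi_1$ carries no logarithms. So $A(s)$ has a pole at $\half$ by Step 2, while $B(s)$ has at most a simple pole by Lemma \ref{residue}. Moreover $A(s)=M(s)B(s)$, where
\[
M(s):\tau\nu^{-s}\times\chi\nu^{-1}\longrightarrow\chi\nu^{-1}\times\tau\nu^{-s}
\]
is the intertwining operator of $\GL_{a+1}$. It is the product of the ratio $L^S(1-s,\tau\otimes\chi)/L^S(2-s,\tau\otimes\chi)$ and of local integrals. These converge near $s=\half$, because the exponents of the $\tau_v$ lie in $(-\half,\half)$. If $L(\half,\tau\otimes\chi)$ were zero, $A(s)$ would be holomorphic at $\half$.
\end{proof}

\section{Proof of Theorem \ref{main2}}

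Raising summands with $b\ge j$ changes neither $c_j$ nor $C_j$. Since $\dim U+2>C_j+\ep$, Lemma \ref{local}(1) shows that Proposition \ref{commute} applies to $\pi$ and to every representation $\Pi$ obtained from it by such raisings. Thus $\CD_u\Pi$ has finite type, and
\begin{equation}\label{shift}
(\CD_u\Pi)_{w\otimes\mu_U\nu^{j/2}}=\CD_u(\Pi_w).
\end{equation}
Let $K>2j+2$. Call a parameter \emph{spread} if the integers $b_i>j$ differ from each other and from $j$ by at least $K$. Repeated raising makes any parameter spread: first raise the largest summand many times, then the two largest, and so on.

\begin{lem}\label{spread}
Suppose that the parameter of $\Pi$ is spread, or is obtained from a spread parameter by replacing one summand $(\tau,j)$ by $(\tau,j+2)$. Then $\CD_u\Pi$ is discrete.
\end{lem}

\begin{proof}
By \eqref{shift} and Lemma \ref{L2}(1), it suffices to show that a segment $w$ with $\CD_u(\Pi_w)\ne0$ has centre less than $-j/2$. Its first letter $\rho$ comes from a summand $(\tau',b)$, and $\CD_u(\Pi_\rho)\ne0$. Lemma \ref{local}(2), applied to $(h,u)$, rules out $b\le j$. If $b\ge j+K$, the centre is at most $-(K-2)/4$ by Lemma \ref{first}(2).

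It remains to treat $\rho=\tau\nu^{-(j+1)/2}$. Then $\Pi_\rho$ is discrete with a spread parameter. Lemma \ref{local}(2), applied to $\Pi_\rho$, rules out a second letter $\tau\nu^{-(j-1)/2}$. So $w=\rho$, with centre $-(j+1)/2$.
\end{proof}

We first determine the parameter of $\CD_u\pi$. Fix $w$ and a cuspidal $\sigma$ that is not orthogonal to $(\CD_u\pi)_w$. Raise the summands with $b_i>j$ repeatedly, until the parameter $\Psi$ is spread. By \eqref{markedword} and \eqref{shift}, the bases can be chosen so that $\sigma$ is not orthogonal to $(\CD_u\Pi)_{w_1w}$, for a word $w_1$ with
\[
w_1+w_1^\vee=\supp\big((\Psi^{(j)}-\psi^{(j)})\otimes\mu_U\big).
\]
By Lemma \ref{spread}, this cuspidal component belongs to a representation in the discrete spectrum of $G'$. Let $\Psi'$ be its parameter, and put $\psi''=\Psi'-\Psi^{(j)}\otimes\mu_U$. Then
\[
\supp\psi''=w+w^\vee+\supp\psi_\sigma-\supp(\psi^{(j)}\otimes\mu_U).
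\]
So the virtual parameter $\psi''$ does not depend on $K$. For large $K$ it has no summand in common with $\Psi^{(j)}\otimes\mu_U$. Since $\Psi'$ is effective, so is $\psi''$. Its degree is $1$ if $j$ is critical and $0$ otherwise. In the critical case, the condition on the determinant of $\Psi'$ forces $\psi''=(\chi\mu_U,1)$. This gives the parameters in (1) and (2).

Now let $j$ be critical and $(\tau,j)\in\psi$. Start from $\Pi$ as above, with $K$ large, and take a base with non-zero descent. Raise the summands with $b>j$ together with $(\tau,j)$, and call the result $\Pi'$. No two letters of $\Sigma_J$ form a segment, and $\rho=\tau\nu^{-(j+1)/2}$ has the largest exponent. By \eqref{markedword} and Lemma \ref{order}, $\CD_u(\Pi'_\rho)\ne0$. So $\CD_u\Pi'$ has the word $\tau\mu_U\nu^{-1/2}$, and it is discrete by Lemma \ref{spread}. By what we have just proved, its parameter consists of $(\tau\mu_U,2)$, of $(\chi\mu_U,1)$, and of large summands that are far apart. The character $\chi$ is unchanged because $\omega_\tau=1$. Proposition \ref{central} gives $L(\half,\tau\otimes\chi)\ne0$. Since $\chi$ does not depend on $\tau$, this proves (2).

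Finally let $j=1$. The segments that are words of $\pi$ have centres at most $-\half$. By \eqref{shift}, those of $\CD_u\pi$ have centres at most $0$. So (3) follows from Lemma \ref{L2}(2).\qed

\section{Proof of Theorem \ref{sharp}}

Call $\psi$ \emph{attained} if a discrete representation with parameter $\psi$, on some $G(V)$ of the given kind, supports $\eta^\flat(\psi)$. By Theorem \ref{main} it suffices to show that $\psi$ is attained.

For $\Mp(V)$, conjugation by rational similitudes twists parameters by arbitrary quadratic characters and preserves $\Fp(\pi)$. An orthogonal parameter of odd degree has exactly one quadratic twist that is a parameter for a symplectic group. Obstructed levels and the hypothesis of Theorem \ref{sharp} are invariant under quadratic twists. So when $V$ is symplectic we work up to such twists and omit $\mu_U$.

We use induction on $N$, the case $N=0$ being trivial. The hypothesis passes to $\psi^{(1)}$ and $\psi^{(2)}$, so both are attained. Put
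\[
c=c_1,\quad q'=\eta^\flat(\psi^{(1)}),\quad q=\eta^\flat(\psi^{(2)}),\quad
\psi^+=\boxplus_i(\tau_i,b_i+1).
\]
In each case below, the formula for $\eta^\flat(\psi)$ comes from \eqref{rows}. By \eqref{levi}, if the base of a marked form supports $p$, then the representation that the form generates supports $[\dim Y,\dim Y]\cup p$.

\medskip
\noindent\textbf{Case (1):} $\ep=0$ and $c_2=c$. Here $\eta^\flat(\psi)=[c,c]\cup q$. Start from a base with parameter $\psi^{(2)}$ that supports $q$, and raise all pairs $(\tau_i,b_i-2)$. The result has parameter $\psi$ and supports $\eta^\flat(\psi)$.

\medskip
\noindent\textbf{Case (2):} $\ep=0$ and $c_2<c$. Here $c$ is not good, $\eta^\flat(\psi)=[c-1]\cup q'$ and $q'_1<c$. Start from a base with parameter $\psi^{(1)}$ that supports $q'$, and raise all pairs $(\tau_i,b_i-1)$. We get $\Pi$ with parameter $\psi^+$ that supports $[c,c]\cup q'$. By (F4) it supports $[c+1,c-1]\cup q'$. Descend along the block of size $c+1=M_1(\psi^+)$. By Theorem \ref{main2} and Proposition \ref{compose}(1), the descent is discrete, has parameter $\psi$, and supports $\eta^\flat(\psi)$.

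\medskip
\noindent\textbf{Case (3):} $\ep=1$ and $c$ is not good. Here $\eta^\flat(\psi)=[c+1]\cup q'$ and $q'_1\le c$. If $c=1$, then $G$ is metaplectic, and the theta series of a Weil representation support $[2\,1^{N-2}]=\eta^\flat(\psi)$. Otherwise form $\Pi$ as in Case (2). Now $M_1(\psi^+)=c-1$, and we conclude by Proposition \ref{compose}(2) and Theorem \ref{main2}.

\medskip
\noindent\textbf{Case (4):} the level $1$ is critical and not obstructed. Here $\eta^\flat(\psi)=[c,c_2]\cup q$ and $q_1\le c_2$. Choose a quadratic $\chi$ with $L(\half,\phi_1\otimes\chi)\ne0$. Let $\psi_*$ be the sum of the summands of $\psi$ with $b_i\ge2$. We first construct a form $F$ with parameter $\psi_*^+\boxplus(\chi,1)$, marked by the summands of $\psi_*^+$, whose base supports $[c_2]\cup q$. If $c_2=0$, take the constant function on $\Sp_0$.

If $c_2>0$, raise as in Case (1) to get $\pi_*$ with parameter $\psi_*$ that supports $[c_2,c_2]\cup q$. The multiplicity space of the two new blocks is a hyperbolic plane. Each anisotropic line in it splits off a block $u$ of size $c_2$, and $\chi_U$ runs through all quadratic characters as the line varies. Choose the line so that the character in Theorem \ref{main2}(2) is $\chi$. By Proposition \ref{compose}(1), some $\varphi_*\in\pi_*$ has a descent $F_*$ that supports $[c_2]\cup q$.

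Raise all summands of $\psi_*$, with base $\varphi_*$, and apply $\CD_u$. By Theorem \ref{main2}, this descent is discrete with parameter $\psi_*^+\boxplus(\chi,1)$, which is multiplicity free. The parameter determines the infinitesimal character up to outer automorphisms (\cite{Ar13}, \cite{Sh24}), so the descent consists of automorphic forms. By Proposition \ref{commute} and \eqref{marked}, it contains a marked form $F$ with base $F_*$, as required.

Now apply Proposition \ref{raise} to $F$ and the pairs $(\tau,0)$ with $\tau$ in $\phi_1$. The only unmarked summand is $(\chi,1)$, so this is allowed. We get a representation with parameter $\psi^+\boxplus(\chi,1)$ that supports $[c,c,c_2]\cup q$. For this parameter $M_1=c$, and we descend as in Case (2).

\medskip
\noindent\textbf{Case (5):} the level $1$ is obstructed. Here $\eta^\flat(\psi)=[c-2,c_2+2]\cup q$ if $c-c_2\ge4$, and $\eta^\flat(\psi)=[c-1,c-1]\cup q$ if $c-c_2=2$. Let $\sigma$ be as in the theorem. The parameter $\psi^{(1)}\boxplus(\sigma,1)$ is discrete. Since $\psi^{(2)}$ is attained, Case (2) gives a form with this parameter, on a group $G(V_0)$, that supports $[c_2+2]\cup q$. Take it as a base and raise all pairs $(\tau_i,b_i-1)$. This is allowed because $L(\half,\phi_1\times\sigma)\ne0$. We get $\Pi$ with parameter $\Psi=\psi^+\boxplus(\sigma,1)$ that supports an element $y=y_Y+y_0$ of type
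\[
p=[c,c,c_2+2]\cup q .
\]

We claim that $p\notin\Fp^m(\Pi)$. Suppose the contrary. Let $h$ and $Z$ be as in \eqref{levi}, and let $t$ run through the centre of $\GL(Y)(\BA)$. Let $\mathcal E_+$, $\mathcal E_-$ and $\mathcal E_\infty$ be the spaces of functions $t\mapsto\CF_{h+xZ,y}(\varphi)(t)$, $\varphi\in\Pi$, for $x$ small and positive, small and negative, and large, respectively. Let $n_a$ be the trace of $Z$ on $\Fg^h_a\cap\Fg^Z_{>0}$, so that $n_a=n_{-a}$. By (F1) and (F3),
\[
\mathcal E_-=|t|^{-n_1}\mathcal E_+,\qquad
\mathcal E_+=|t|^{-(n_2+n_3+\cdots)}\mathcal E_\infty .
\]
There is an element of $G(k)$ that fixes $h$ and $y$ and sends $Z$ to $-Z$. Namely, take the reflection interchanging $Y$ and $Y^*$ in the multiplicity space of the two blocks of size $c$, and in the orthogonal case multiply it by $-1$ on the block of size $c_2+2$. So $t\mapsto t^{-1}$ interchanges $\mathcal E_+$ and $\mathcal E_-$, and preserves $|t|^{-n_1/2}\mathcal E_+$.

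We have $\delta^{1/2}(t)=|t|^{\frac12\sum_an_a}$. Hence the set of real exponents $d$ of $\delta^{-1/2}\mathcal E_\infty$ is symmetric about $-\half(n_0+n_1)$. To compute $n_0+n_1$ we count irreducible $\mathfrak{sl}_2$-modules. There are $\dim V_0$ of them in $\Fg^Z_1=Y\otimes V_0$, because the parts of $y_0$ are at most $c$. There are $\lfloor c/2\rfloor$ of them in $\Fg_2^Z$. Since $\dim V_0$ is $N-c+2$ in the symplectic case and $N-c+3$ in the orthogonal case,
\[
n_0+n_1=\dim V_0+2\lfloor c/2\rfloor=N+2 .
\]
By \eqref{marked}, the weight $-N/2$ of $\Sigma_J$ is one of the exponents $d$. So $-N/2-2$ is another. But Lemma \ref{local}(3), applied to $\Psi$ with $m=3$, gives $d>-N/2-3/2$. This contradiction proves the claim.

So $\Pi$ supports a partition $p'>p$. By Theorem \ref{main},
\[
p'\le\eta^\flat(\Psi)=[c+2]\cup\eta^\flat(\psi).
\]
The partitions $p$ and $\eta^\flat(\Psi)$ have the same partial sums from the third on. We have $p'_1>c$, as otherwise $p'=p$. We have $p'_1\ne c+1$, as otherwise $s_2(p')=2c+2$ would be too large. So $p'_1=c+2$, and this forces $p'=\eta^\flat(\Psi)$. Finally $M_1(\Psi)=c+2$ and $\Psi^{(1)}=\psi$, and we descend as in Case (2).\qed

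\section{On the optimality of the bound}

The critical levels depend only on the partition $p(\psi)$, and $\eta^\flat(\psi)$ depends only on $p(\psi)$ and the set of obstructed levels.

\begin{thm}
Let $k=\BQ$, and fix one of the four kinds of groups. Let $p^\vee$ be a partition of the type of the dual group, and let $B$ be a set of critical levels, each occurring at least four times as a part of $p^\vee$. Then there is a discrete parameter $\psi$ with $p(\psi)=p^\vee$, whose set of obstructed levels is $B$, and a discrete representation $\pi$ with parameter $\psi$ and $\Fp^m(\pi)=\{\eta^\flat(\psi)\}$.
\end{thm}

\begin{proof}
Let $\sigma$ be the adjoint lift of Ramanujan's form $\Delta$. We identify eigenforms of level one with the representations that they generate. All of these are tempered.

Let $f_0$ be the cusp form of weight $22$. Its Saito--Kurokawa lift is Igusa's cusp form of weight $12$, whose restriction to the diagonal is a non-zero multiple of $\Delta\times\Delta$. By Ichino's formula (\cite{Ic05}), $L(\half,f_0\times\sigma)$ is a non-zero multiple of the square of this period. So it is non-zero.

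For $i\ge1$, the Rankin--Cohen bracket $[\Delta,\Delta]_{2i}$ is a cusp form of weight $24+4i$. It is non-zero, since its second Fourier coefficient is the coefficient of $x^{2i}$ in $(1-x^2)^{2i+11}$. Choose an eigenform $f_i$ that is not orthogonal to it. The trilinear period on $f_i\times\Delta\times\Delta$ is then non-zero, and by \cite{HK04} so is
\[
L(\half,f_i\times\Delta\times\Delta)=L(\half,f_i)\,L(\half,f_i\times\sigma).
\]
For every quadratic $\chi$, the root numbers of $f_0\otimes\chi$ and $f_1\otimes\chi$ are $-\chi(-1)$ and $\chi(-1)$. So one of the two central values vanishes.

Let $j\equiv\ep$ occur $2m$ times in $p^\vee$. Put $\phi_j=f_0\boxplus\cdots\boxplus f_{m-1}$ if $j\in B$, and $\phi_j=f_1\boxplus\cdots\boxplus f_m$ otherwise. To the remaining parts of $p^\vee$ attach distinct quadratic characters, with trivial product if the group is symplectic. The obstructed levels of the resulting parameter are those in $B$, and Theorem \ref{sharp} applies with the above $\sigma$.
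\end{proof}

The example for $\Sp_{24}$ in the introduction is the case $\phi=f_0\boxplus f_1$.

\end{document}
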